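\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\IIm}{\operatorname{Im}}
\newcommand{\dimH}{\dim_{\mathcal H}}

\title{All rank one perturbations of Gaussian multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
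We describe simultaneously all Clark measures of the inner function generated by a subcritical Gaussian multiplicative chaos. Almost surely, each of them is the chaos of an explicit field plus finitely many atoms. The parameters for which there are at least $k$ atoms form a set of Hausdorff dimension $1-k(2-\gamma^2)^2/(8\gamma^2)$ when this number is positive, and there are none otherwise.
\end{abstract}

\maketitle

\section{Introduction}
Let $\mu$ be a non-zero finite positive measure on the unit circle $\T$, which we identify with $\R/2\pi\Z$. It generates an analytic self map $\varphi$ of the unit disc $\D$ by
\begin{equation}\label{eq:phi}
\varphi=\frac{h-1}{h+1},\qquad h(z)\coloneqq\int_\T\frac{e^{ix}+z}{e^{ix}-z}\,d\mu(x).
\end{equation}
The \emph{Clark measures} $\nu_\alpha$, $|\alpha|=1$, of $\varphi$ are determined by their Poisson integrals,
\begin{equation}\label{eq:clark}
P[\nu_\alpha](z)\coloneqq\int_\T\frac{1-|z|^2}{|e^{ix}-z|^2}\,d\nu_\alpha(x)=\frac{1-|\varphi(z)|^2}{|\alpha-\varphi(z)|^2},
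\end{equation}
so that $\nu_1=\mu$. Up to normalization they are the spectral measures of the unitary rank one perturbations of multiplication by $e^{ix}$ on $L^2(\mu)$ along the constant function, and their atoms are the eigenvalues. See \cite{Cla72,PS06,Sak07}.

As a step towards a random spectral theory based on Clark measures, Huang and Saksman \cite{HS23} took for $\mu$ a \emph{Gaussian multiplicative chaos}. Let $X$ be a centered Gaussian field on $\T$ with
\begin{equation}\label{eq:cov}
\E[X(x)X(y)]=\log\frac1{|e^{ix}-e^{iy}|}+g(x,y),\qquad g\in W^{s,2}(\T^2),\quad s>1.
\end{equation}
The \emph{canonical field} $X_c$ is the one with $g=0$. We assume throughout that $X$ is non-degenerate, in the sense that $\langle X,f\rangle$ has positive variance for every non-zero real $f\in W^{-1/2,2}(\T)$ of mean zero. This holds for $X_c$. Fix a smooth even probability density $\psi$ supported in $[-1,1]$, put $\psi_\eps=\eps^{-1}\psi(\cdot/\eps)$, and for any real distribution $Y$ set
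\[
\M_\eps[Y]\coloneqq\exp\Big(\gamma\,\psi_\eps*Y(x)-\frac{\gamma^2}2\E\big[(\psi_\eps*X(x))^2\big]\Big)\,dx .
\]
For $\gamma\in(0,\sqrt2)$ the chaos is the limit in probability $\mu=\lim_{\eps\to0}\M_\eps[X]$. In the critical case $\gamma=\sqrt2$ one includes a factor $\sqrt{\log(1/\eps)}$ in $\M_\eps$. It is shown in \cite{HS23} that $\varphi$ is almost surely a Blaschke product and, for $g\in W^{2,2}$, that its zeroes have convergence exponent $1-\gamma^2/8$. Here we answer the basic spectral question about this model: what are the measures $\nu_\alpha$?

For general $\mu$ they may be very different from $\mu$. A rank one perturbation can turn singular continuous spectrum into pure point spectrum \cite{Don65}, and it can change the Hausdorff dimension \cite{dRJLS96}. Theorems on random operators usually hold for almost every $\alpha$, and localization is known to fail on a dense $G_\delta$ set of parameters \cite{Gor94,dRMS94}. For the chaos, the closest earlier result is due to Chhaibi and Najnudel \cite{CN19}, with a second proof for $\gamma<\sqrt2$ by Lambert and Najnudel \cite{LN24}. It says that the normalized chaos of $X_c$ has independent rotation invariant Verblunsky coefficients, and it implies that each \emph{fixed} perturbation of this measure has the same law. The dimension of the spectral measure in such models, for a fixed or almost every parameter, is computed in \cite{KLS98}, \cite[Theorem~12.7.7]{Sim05} and \cite{AN22}. These results leave out a null set of parameters, and all the eigenvalues in our model belong to that null set.

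Formula \eqref{eq:clark} suggests that $\nu_\alpha$ is ``$|1-\varphi|^2|\alpha-\varphi|^{-2}\mu$''. This cannot be literally true, since the Clark measures are mutually singular. However, the density can be moved into the field. Define
\begin{equation}\label{eq:Xalpha}
X_\alpha\coloneqq X+\frac2\gamma\log\left|\frac{1-\varphi}{\alpha-\varphi}\right|,
\end{equation}
where the last term is a function in $L^2(\T)$. We say that a finite atomless measure $\nu$ is \emph{the chaos of} a distribution $Y$ if every subsequence of $(\M_{2^{-n}}[Y])_{n\ge1}$ has a further subsequence which converges to $\nu$ vaguely on the complement of a finite set. There is at most one such $\nu$.

\begin{theo}\label{thm1}
Let $\gamma\in(0,\sqrt2)$. Almost surely, the following holds for every $\alpha$. The measure $\nu_\alpha$ has finitely many atoms, and its continuous part $\nu_\alpha^c$ is the chaos of $X_\alpha$. Moreover, $\nu^c_\alpha$ has full support and
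\[
\lim_{\eps\to0}\frac{\log\nu_\alpha((x-\eps,x+\eps))}{\log\eps}=1-\frac{\gamma^2}2\qquad\text{for $\nu_\alpha^c$-almost every $x$.}
\]
\end{theo}

Our second result counts the atoms. For an arc $I$, let $E_k(I)$ be the set of $\alpha$ such that $\nu_\alpha$ has at least $k$ atoms in $I$, and put
\[
\kappa\coloneqq\frac{(2-\gamma^2)^2}{8\gamma^2}.
\]

\begin{theo}\label{thm2}
Let $\gamma\in(0,\sqrt2]$ and $k\geq1$. Almost surely:
\begin{enumerate}
\item If $k\kappa\geq1$, then $E_k(\T)$ is empty.
\item If $k\kappa<1$, then $\dimH(E_k(I)\cap J)=1-k\kappa$ for all open arcs $I$ and $J$.
\item The set of points where $\varphi$ has a finite angular derivative is empty if $\kappa\geq1$, and has Hausdorff dimension $1-\kappa$ if $\kappa<1$.
\end{enumerate}
\end{theo}

For $\gamma<\sqrt2$, the largest number of eigenvalues that these perturbations can have is therefore the deterministic number $\lceil1/\kappa\rceil-1$. The subcritical phase contains infinitely many phase transitions: a $k$-th eigenvalue is possible exactly when
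\[
\gamma>\gamma_k\coloneqq\sqrt{2+2/k}-\sqrt{2/k},
\]
and the thresholds $\gamma_1=2-\sqrt2$, $\gamma_2=\sqrt3-1,\dots$ increase to $\sqrt2$.

The theorems also apply to the infinite CMV matrix of the circular $\beta$-ensemble. Its Verblunsky coefficients $(a_j)_{j\geq0}$ are independent and rotation invariant, with $|a_j|^2$ of law $\mathrm{Beta}(1,\beta(j+1)/2)$. By \cite[Theorem~2.1]{CN19}, for $\beta\geq2$ its spectral measure has the law of the normalized chaos of $X_c$ with $\gamma^2=4/\beta$. The spectral measures for the coefficients $(\lambda a_j)_{j\ge0}$, $|\lambda|=1$, form the corresponding Clark family \cite[Section~3.2]{Sim05}. We thus obtain:

\begin{coro}
Let $\beta>2$. Almost surely, for every $\lambda$ the CMV matrix with coefficients $(\lambda a_j)_{j\geq0}$ has at most $\lceil8\beta/(\beta-2)^2\rceil-1$ eigenvalues, and the continuous part of its spectral measure has exact dimension $1-2/\beta$. The bound is attained for a dense set of $\lambda$.
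\end{coro}

For $\beta=4$, for instance, the maximum is seven.

The proofs start from a nonlinear symmetry of the canonical field. Let $M=\mu(\T)$, and let $\varphi_0$ be the function generated by $\mu/M$, so that $\varphi_0(0)=0$. For $t\in\R$ define a measure $\sigma_t$ and a field $Y_t$ by
\begin{equation}\label{eq:flow}
P[\sigma_t]=M\,\frac{1-|\varphi_0|^2}{|e^{it}-\varphi_0|^2},\qquad Y_t=X+\frac2\gamma\log\left|\frac{1-\varphi_0}{e^{it}-\varphi_0}\right|.
\end{equation}

\begin{theo}\label{thm3}
Let $X=X_c$ and $\gamma\in(0,\sqrt2]$. For each $t$, the pair $(Y_t,\sigma_t)$ has the law of $(X,\mu)$. In particular, $X_c-\frac2\gamma\log|h/M|$ is again a canonical field.
\end{theo}

The statement about $\sigma_t$ alone follows from \cite{CN19}, and for $\gamma<\sqrt2$ the joint statement can be extracted from the coupling in \cite{CN19,LN24}. We give a short direct proof without orthogonal polynomials. It uses a Gaussian integration by parts of the kind that underlies the Ward identities of Liouville theory \cite{KRV19}.

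Finally, parameters $\alpha\in\D$ correspond to the non-unitary contractive perturbations. For non-degenerate fields we extend the first theorem of \cite{HS23} from $\alpha=0$ to all of them.

\begin{theo}\label{thm4}
Let $\gamma\in(0,\sqrt2]$. Almost surely, $(\varphi-\alpha)/(1-\overline\alpha\varphi)$ is a Blaschke product for every $\alpha\in\D$.
\end{theo}

Let us explain the exponent. At spatial resolution $\eps$, the measure $\sigma_t$ changes little when $t$ moves by less than $\eps$. By Theorem~\ref{thm3}, the Clark family thus consists of about $1/\eps$ samples of the chaos. Each puts macroscopic mass on $k$ separated arcs of length $\eps$ with probability about $\eps^{k\kappa}$, and this gives the upper bounds. For Theorem~\ref{thm1} we show that, once boundedly many short arcs are discarded, the chaos misbehaves with probability at most a high power of $\eps$. The lower bounds are proved differently: we construct $k$-fold points of the Hilbert transform of $\mu$ on the set where $\mu$ is very thin.

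We do not prove Theorem~\ref{thm1} at $\gamma=\sqrt2$, and we do not treat supercritical chaos.

\section{Log-correlated fields, chaos measures and Clark measures}\label{sec:prelim}
We write $a=\gamma^2/2\in(0,1]$, so that $\kappa=(1-a)^2/(4a)$. The distance on a circle is denoted by $|x-y|$, and $B(x,\eps)$ is an open ball. Fourier coefficients are $\hat f(n)=\frac1{2\pi}\int_\T fe^{-inx}dx$. Constants in $\lesssim$ and $\asymp$ never depend on the scales $\eps,\rho,r$.

\subsection{The reference field}
By the \emph{reference field} we mean $X_c$ plus an independent standard Gaussian constant. Its covariance is $C(x-y)$, where $C(x)=1-\log|1-e^{ix}|$, and its Cameron--Martin norm is
\[
\|f\|_*^2=|\hat f(0)|^2+2\sum_{n\in\Z}|n||\hat f(n)|^2 .
\]
Except in Lemma~\ref{lem:reduction}, $X$ denotes the reference field from now on.

We use a standard decomposition into scales, compare \cite{BM03}. For $0<\rho\leq1$ let
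\[
K_\rho(x)=\int_0^\rho\Big(1-\frac{|x|}u\Big)_+\frac{du}u=\Big(\log\frac\rho{|x|}-1+\frac{|x|}\rho\Big)\mathbf 1_{|x|<\rho}.
\]
The integrand is positive definite on $\T$. So is $C-K_1$, because $\hat K_1(0)\le\hat C(0)$ and
\[
2\pi\hat K_1(n)=\frac1{|n|}\int_0^{|n|}\frac{4\sin^2(u/2)}{u^2}\,du\leq\frac\pi{|n|}=2\pi\hat C(n),\qquad n\ne0.
\]
Hence we may realize $X=U^\rho+V^\rho$ for all $\rho\le1$, where $V^\rho$ has covariance $K_\rho$, and for $\rho'<\rho$ the stationary fields $U^\rho$, $V^\rho-V^{\rho'}$ and $V^{\rho'}$ are independent. The restrictions of $V^\rho$ to sets at mutual distance at least $\rho$ are independent. The field $U^\rho$ is continuous, and
\begin{equation}\label{eq:U}
\E[U^\rho(x)^2]=2+\log(1/\rho),\qquad\E[(U^\rho(x)-U^\rho(y))^2]\lesssim|x-y|/\rho .
\end{equation}
In particular, $\sup_{|x|\leq\rho}|U^\rho(x)-U^\rho(0)|$ has Gaussian tails, uniformly in $\rho$.

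\subsection{Gaussian multiplicative chaos}
Let $\mu^\rho$ be the chaos built from $V^\rho$, with the normalization of $V^\rho$, and let $\mu^\rho_\eps$ be its mollified approximation. Then
\begin{equation}\label{eq:factor}
\mu=e^{\gamma U^\rho-a\E[(U^\rho)^2]}\mu^\rho=e^{-2a}\rho^ae^{\gamma U^\rho}\mu^\rho .
\end{equation}
We need the following known properties.

\begin{fact}[Carrier]\label{fact:carrier}
Almost surely, $\mu$ and $\mu^\rho$ are singular, atomless and of full support. If $\gamma<\sqrt2$, they vanish on all sets of Hausdorff dimension less than $1-\gamma^2/2$.
\end{fact}

\begin{fact}[Scaling and moments]\label{fact:moments}
The image of $\rho^{-1}\mu^\rho|_{[-\rho,\rho]}$ under $x\mapsto x/\rho$ has the law of $\mu^1|_{[-1,1]}$. For $0<p<1/a$ and arcs with $|I|\leq2\rho$,
\[
\E[\mu^\rho(I)^p]\lesssim\rho^p(|I|/\rho)^{\xi(p)},\qquad\xi(p)\coloneqq(1+a)p-ap^2 .
\]
If $a<1$, then also $\E[\mu^\rho_\eps(I)^p]\lesssim\rho^p$ for $\eps\leq\rho$, and $\E\mu^\rho$ is the Lebesgue measure.
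\end{fact}

\begin{fact}[Shifts]\label{fact:shifts}
For smooth $f$, the law of $X+f$ has a density with respect to the law of $X$, of $L^2$-norm $e^{\|f\|_*^2/2}$, and the shift turns $\mu$ into $e^{\gamma f}\mu$. If $\lambda$ is the chaos of the same field with parameter $q\in(-\sqrt2,\sqrt2)$, then for measurable $F\geq0$,
\[
\E\int_\T F(x,\mu)\,d\lambda(x)=\int_\T\E\big[F\big(x,e^{\gamma qC(\cdot-x)}\mu\big)\big]\,dx .
\]
The same formula holds with $V^1,\mu^1,K_1$ in place of $X,\mu,C$.
\end{fact}

For these facts see \cite{Kah85,RV14,Ber17} when $\gamma<\sqrt2$, and \cite{DRSV14,JSW19,Pow21} when $\gamma=\sqrt2$. Summing Fact~\ref{fact:moments} with a small $p$ over dyadic annuli gives the usual Seiberg bound: almost surely,
\begin{equation}\label{eq:seiberg}
\int_\T|x|^{-b}\,d\mu^1(x)<\infty\qquad\text{for }b<1+a .
\end{equation}
We also need a polynomial rate of convergence. A proof is included in Appendix~\ref{sec:appendix}.

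\begin{lemm}\label{lem:rate}
Let $a<1$. There is $c_0>0$ such that for $\eps^{1/2}\leq\rho\leq1$ and every bounded Borel function $f$,
\[
\E|\mu^\rho_\eps(f)-\mu^\rho(f)|\lesssim\eps^{c_0}\sup|f| .
\]
\end{lemm}

\subsection{Clark measures}
Put
\[
G_\mu(x)=\int_\T\frac{d\mu(y)}{|x-y|^2},\qquad H_\mu(x)=\int_\T\cot\frac{x-y}2\,d\mu(y),
\]
where $H_\mu(x)$ is considered only when $G_\mu(x)<\infty$. We call such points \emph{thin}.

\begin{fact}[Atoms]\label{fact:atoms}
The function $\varphi$ has a finite angular derivative at $x$ if and only if $x$ is an atom of some $\nu_\alpha$. A thin point $x$ is an atom of $\nu_\alpha$ for $\alpha=(iH_\mu(x)-1)/(iH_\mu(x)+1)$.
\end{fact}

The first statement is in \cite{PS06,Sak07}. The second is the Aronszajn--Donoghue criterion. Indeed, at a thin point $|h(re^{ix})-iH_\mu(x)|\lesssim1-r\lesssim\RRe h(re^{ix})$, and therefore $P[\nu_\alpha](re^{ix})\gtrsim(1-r)^{-1}$.

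\begin{lemm}[Reduction]\label{lem:reduction}
It suffices to prove Theorems~\ref{thm1}, \ref{thm2} and \ref{thm4} for the reference field. In the first two, the family $(X_\alpha,\nu_\alpha)$ may be replaced by $(Y_t,\sigma_t)$.
\end{lemm}
\begin{proof}
We have $\varphi=\tau\circ\varphi_0$ for an automorphism $\tau$ of $\D$ with $\tau(1)=1$. If $\alpha=\tau(e^{it})$, then \eqref{eq:clark} gives $\nu_\alpha=c\,\sigma_t$ with $c=(M|\tau'(e^{it})|)^{-1}$. The functions $\gamma(X_\alpha-X)$ and $\gamma(Y_t-X)$ are the boundary values of $\log(P[\nu_\alpha]/P[\mu])$ and $\log(P[\sigma_t]/P[\mu])$. Hence $X_\alpha=Y_t+\gamma^{-1}\log c$, which proves the second claim. The same computation shows that all the conclusions are unchanged when a constant is added to the field.

Now let $X$ be as in \eqref{eq:cov}, and put $b(x)=\gamma g(x,x)/2$. This function is continuous, and it lies in $W^{1/2,2}(\T)$ by the trace theorem. Up to a factor converging uniformly to a constant, $\M_\eps[Y]$ equals the measure $\M_\eps[Y-b]$ formed with the normalization of the reference field. It is thus enough to know that $X-b$ and $X_c$ have equivalent laws modulo constants.

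On functions of mean zero, the covariance operator of $X$ is $A^{1/2}(\mathrm{Id}+T)A^{1/2}$, where $A$ is that of $X_c$. The operator $T$ is Hilbert--Schmidt, since $\sum|m||n||\hat g(m,n)|^2<\infty$. Non-degeneracy says that $\mathrm{Id}+T$ is injective, hence invertible. The Feldman--H\'ajek and Cameron--Martin theorems give the equivalence.
\end{proof}

\section{Invariance property for the canonical field}

\subsection{The Clark flow in Fourier coordinates}
Each $\sigma_t$ has mass $M$. Write $y_n(t)=\hat Y_t(n)$ and $c_n(t)=M^{-1}\int e^{-inx}d\sigma_t$, so that
\[
h_t\coloneqq\frac{e^{it}+\varphi_0}{e^{it}-\varphi_0}=1+2\sum_{n\geq1}c_n(t)z^n .
\]
The function $\log(1-e^{-it}\varphi_0)$ has bounded imaginary part, so it belongs to $H^2$. Hence the formula for $Y_t$ in \eqref{eq:flow} also holds for the harmonic extensions. Differentiating inside $\D$ we find $\partial_th_t=-\frac i2(h_t^2-1)$ and $\partial_tY_t=\gamma^{-1}\IIm h_t$. In coordinates,
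\begin{equation}\label{eq:ode}
\dot M=\dot y_0=0,\qquad\dot y_n=-\frac i\gamma c_n,\qquad\dot c_n=-i\Big(c_n+\sum_{j=1}^{n-1}c_jc_{n-j}\Big),\qquad n\geq1 .
\end{equation}
Since $|c_n|\leq1$, we get $|\dot y_n|\le1/\gamma$ and $|\dot c_n|\leq n$. This yields two deterministic bounds:
\begin{equation}\label{eq:lip}
|\sigma_t(f)-\sigma_s(f)|\leq M|t-s|\sum_{n\in\Z}|n||\hat f(n)|,\qquad\|\psi_\eps*(Y_t-Y_s)\|_\infty\lesssim\frac{|t-s|}\eps .
\end{equation}

\subsection{Proof of the invariance property}
We prove Theorem~\ref{thm3} for the reference field. The canonical case follows by subtracting the conserved mean $y_0$.

Fix $N$, and let $w=(M,y_0,\dots,y_N,c_1,\dots,c_N)$ be the coordinates at time $0$. They form a random point of $\Omega=(0,\infty)\times\R\times\mathbb C^{2N}$. The system \eqref{eq:ode} defines a smooth vector field $\mathcal L$ on $\Omega$. It is triangular, so it generates a flow $\Theta_t$ defined for all times. We claim that
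\begin{equation}\label{eq:ward}
\E[M\,\mathcal LF(w)]=0\qquad\text{for all }F\in C_c^\infty(\Omega).
\end{equation}
Granting this, apply it to $(F\circ\Theta_t)/M$. As $\mathcal LM=0$, we obtain $\frac d{dt}\E[F(\Theta_tw)]=0$. Since $N$ is arbitrary, this proves the theorem.

To prove \eqref{eq:ward}, let $X_\eps=\psi_\eps*X$, with covariance $C_\eps$, and let $\mu_\eps=\M_\eps[X]$. Denote by $F_\eps(X_\eps)$ the value of $F$ at the coordinates of $(X_\eps,\mu_\eps)$. The function $x\mapsto\E[F_\eps(X_\eps+\gamma C_\eps(\cdot-x))]$ is smooth and periodic, so its derivative has integral zero. By the Cameron--Martin formula, this says that
\begin{equation}\label{eq:wardeps}
\E\big[DF_\eps(X_\eps)[u_\eps]\big]=0,\qquad u_\eps(y)\coloneqq-\int_\T C_\eps'(y-x)\,d\mu_\eps(x).
\end{equation}
We compute the derivatives of the coordinates in the direction $u_\eps$, using
\[
-C'(x)=\sum_{n\geq1}\sin nx=\frac12\cot\frac x2 .
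\]
First, $\hat u_\eps(0)=0$, and $\hat u_\eps(n)\to-\frac i2Mc_n=\frac{\gamma M}2\dot y_n$ for $n\ge1$. Next, since $C_\eps'$ is odd, the derivative of $\mu_\eps(f)$ is
\[
\gamma\int fu_\eps\,d\mu_\eps=-\frac\gamma2\iint(f(y)-f(x))\,C_\eps'(y-x)\,d\mu_\eps(x)\,d\mu_\eps(y).
\]
For smooth $f$ the integrand is uniformly bounded, because $|C'_\eps(x)|\lesssim1/|x|$, and it converges locally uniformly off the diagonal. As $\mu$ has no atoms, the expression converges in probability to
\[
\frac\gamma4\iint(f(y)-f(x))\cot\frac{y-x}2\,d\mu(x)\,d\mu(y).
\]
This vanishes for $f=1$. For $f(x)=e^{-inx}$, put $p=e^{-iy}$ and $q=e^{-ix}$. The integrand is then
\[
i\,(p^n-q^n)\frac{q+p}{q-p}=-i\Big(p^n+q^n+2\sum_{j=1}^{n-1}p^jq^{n-j}\Big),
\]
so the limit equals $\frac\gamma2M^2\dot c_n$.

We have shown that $DF_\eps(X_\eps)[u_\eps]\to\frac\gamma2M\mathcal LF(w)$ in probability. These variables are uniformly bounded, since the total mass is bounded above and below on the support of $F$. Hence \eqref{eq:wardeps} implies \eqref{eq:ward}.\qed

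\section{Proof of the upper bound on the number of atoms}\label{sec:upper}
The upper bounds in Theorem~\ref{thm2} are trivial when $\gamma=\sqrt2$, so we assume $a<1$. The logarithm in the next lemma is what settles the borderline case $k\kappa=1$.

\begin{lemm}\label{lem:heavy}
Fix $k\geq1$ and $\delta\in(0,1)$. If $\eps$ is small and $I_1,\dots,I_k$ are arcs of length $\eps$ at mutual distance at least $\delta/2$, then
\[
\PP\big(\mu(I_j)\geq\delta\text{ for all }j\big)\lesssim\eps^{k(1+\kappa)}\big(\log(1/\eps)\big)^{-k/2}.
\]
\end{lemm}
\begin{proof}
Let $\rho=\delta/2$ and $p=(1+a)/(2a)$. Then $p<1/a$ and $\xi(p)=1+\kappa$. For $|x|\leq\eps$,
\[
K_\rho(x)=K_\eps(x)+\Big(1-\frac\eps\rho\Big)\Big(1-\frac{|x|}\eps\Big)+\Sigma^2,\qquad\Sigma^2\coloneqq\log\frac\rho\eps-1+\frac\eps\rho .
\]
Hence $\mu^\rho(I_j)$ has the law of $e^{\gamma\Sigma Z}R$, where $Z$ is a standard Gaussian independent of $R>0$.

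Condition on $R$ and tilt the law of $Z$ by $e^{p\gamma\Sigma Z}$. Under the tilted law, the variable $\log(e^{\gamma\Sigma Z}R)$ has a density bounded by $1/(\gamma\Sigma)$. Thus, for every $u>0$,
\[
\PP(\mu^\rho(I_j)\geq u)\leq\frac{\E[\mu^\rho(I_j)^p]}{\gamma\Sigma}\int_{\log u}^\infty e^{-pv}\,dv\lesssim\frac{u^{-p}\eps^{1+\kappa}}{\sqrt{\log(1/\eps)}}.
\]
By \eqref{eq:factor}, $\mu\leq W\mu^\rho$ with $W=\sup e^{\gamma U^\rho}$. The variables $W,\mu^\rho(I_1),\dots,\mu^\rho(I_k)$ are independent, and $\E[W^{kp}]<\infty$. Take $u=\delta/W$ and multiply the estimates.
\end{proof}

Fix $\delta$ and work on the event $\{M\leq1/\delta\}$. Let $E_{k,\delta}$ be the set of $t\in[0,2\pi]$ for which $\sigma_t$ has $k$ atoms of mass at least $2\delta$ at mutual distance at least $\delta$. Countably many $\delta$ exhaust all cases, so it suffices to bound these sets.

Choose a family of $O(1/\eps)$ arcs of length $\eps$ such that every arc of length $\eps/2$ lies in one of them. Let $t\in E_{k,\delta}$. Apply \eqref{eq:lip} to a smooth bump $0\le f\le1$ supported in an arc of length $\eps/2$ and equal to $1$ at one of the atoms. We may take $\sum|n||\hat f(n)|\lesssim1/\eps$. We find arcs $I_1,\dots,I_k$ of the family, containing the atoms and at mutual distance at least $\delta/2$, such that
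\begin{equation}\label{eq:witness}
\sigma_s(I_j)\geq\delta,\qquad j=1,\dots,k,
\end{equation}
whenever $|s-t|\leq c\eps$. Here $c>0$ depends only on $\delta$.

Let $N_\eps$ count the tuples $(s,I_1,\dots,I_k)$ satisfying \eqref{eq:witness}, where $s$ runs over a grid of mesh $c\eps$ and the arcs are $\delta/2$-separated members of the family. By Theorem~\ref{thm3} and Lemma~\ref{lem:heavy},
\[
\E[N_\eps]\lesssim\eps^{k\kappa-1}\big(\log(1/\eps)\big)^{-k/2}.
\]
Fatou's lemma gives $\liminf\eps^{1-k\kappa}N_\eps=0$ almost surely along dyadic $\eps$. The set $E_{k,\delta}$ is covered by $N_\eps$ intervals of length $2c\eps$. It is therefore empty if $k\kappa\geq1$, and has zero $(1-k\kappa)$-dimensional Hausdorff measure otherwise.

For $k=1$, the arcs $I_1$ cover all atoms of mass at least $2\delta$ of all the measures $\sigma_t$. By Fact~\ref{fact:atoms}, this gives the upper bound in part (3) as well.\qed

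\section{The continuous part of the Clark measures}
In this section $a<1$, and we prove Theorem~\ref{thm1}.

\subsection{Only boundedly many arcs are bad}
Fix $\eta\in(0,(1-a)/2)$. For a measure $\nu$, put
\[
T_\eps(\nu)=\big\{x:\ \nu(B(x,2\eps))>\eps^{1-a-\eta}\ \text{ or }\ \nu(B(x,\eps/2))<\eps^{1-a+\eta}\big\}.
\]
Given integers $m$ and $n$, set $\eps=2^{-n}$ and $\rho=\rho_n=2^{-\lfloor n/m\rfloor}$, and divide $\T$ into $1/\rho$ equal arcs $Q$. We call $Q$ \emph{bad} for the pair $(X,\mu)$ if
\[
Z_Q\coloneqq|\M_\eps[X](Q)-\mu(Q)|+\mu(Q\cap T_\eps(\mu))>\eps^{2/m}.
\]
The sum of $Z_Q$ over the remaining arcs is at most $\eps^{1/m}$.

\begin{lemm}\label{lem:bad}
There is $m$ such that, for all large $n$, the probability that more than $9m$ arcs are bad is at most $\eps^8$.
\end{lemm}
\begin{proof}
Write $\theta=1/m$ and $U=U^\rho$. Let $\mathcal A$ be the event
\[
\sup|U|\leq6\sqrt\theta\log(1/\eps),\qquad\sup|\psi_\eps*U-U|\leq\eps^{1/4}.
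\]
By \eqref{eq:U} and Dudley's bound, the two suprema have expectations $O(\theta\log(1/\eps))$ and $O(\sqrt{(\eps/\rho)\log(1/\eps)})$. The corresponding pointwise variances are at most $2+\theta\log(1/\eps)$ and $O(\eps/\rho)$. The Borell--TIS inequality gives $\PP(\mathcal A^c)\leq\eps^{10}$ when $\theta$ is small and $n$ is large.

We now condition on $U$ and assume that $\mathcal A$ holds. Then $\mu=w\mu^\rho$ and $\M_\eps[X]=(1+O(\eps^{1/4}))\,w\mu^\rho_\eps$, where the weight $w$ is determined by $U$ and satisfies $w\leq\eps^{-9\sqrt\theta}$. By Lemma~\ref{lem:rate},
\begin{equation}\label{eq:Z1}
\E\big[\,|\M_\eps[X](Q)-\mu(Q)|\,\big|\,U\big]\lesssim\eps^{-9\sqrt\theta}(\eps^{1/4}+\eps^{c_0}).
\end{equation}

For the second term of $Z_Q$, fix $q\in(0,1)$ with $1+q<1/a$ and $c_1\coloneqq q\eta-aq^2>0$. Divide $Q$ into arcs $I$ of length $2\pi\eps/16$, and let $\hat I$ be the concentric arc of length $5\eps$. For $x\in I$ we have $I\subset B(x,\eps/2)$ and $B(x,2\eps)\subset\hat I$. Therefore
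\[
\mu(I\cap T_\eps(\mu))\leq\mu(\hat I)^{1+q}\eps^{-q(1-a-\eta)}+\mu(I)^{1-q}\eps^{q(1-a+\eta)}.
\]
We have $\xi(1\pm q)=1\pm q(1-a)-aq^2$ and $\rho^{p-\xi(p)}\leq\rho^{-1}$. Summing Fact~\ref{fact:moments} over the $O(1/\eps)$ arcs $I$ gives
\begin{equation}\label{eq:Z2}
\E\big[\mu(Q\cap T_\eps(\mu))\,\big|\,U\big]\lesssim\eps^{c_1-18\sqrt\theta-\theta}.
\end{equation}

The exponents $c_0,c_1$ do not depend on $\theta$. We may thus fix $\theta$ so small that \eqref{eq:Z1} and \eqref{eq:Z2} imply $\E[Z_Q\,|\,U]\leq\eps^{6\theta}$ for large $n$. Each arc is then bad with conditional probability at most $\eps^{4\theta}$.

Given $U$, the variable $Z_Q$ depends only on $V^\rho$ in the $3\eps$-neighbourhood of $Q$. Pairwise non-adjacent arcs are therefore conditionally independent. Among any $9m$ arcs there are $3m$ pairwise non-adjacent ones, and there are at most $\eps^{-\theta}$ arcs in all. So the conditional probability of having more than $9m$ bad arcs is at most $(\eps^{-\theta}\eps^{4\theta})^{3m}=\eps^9$.
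\end{proof}

By Theorem~\ref{thm3} and the Borel--Cantelli lemma, the following holds almost surely. For all large $n$ and all $s\in\eps^5\Z\cap[0,2\pi]$, the pair $(Y_s,\sigma_s)$ has at most $9m$ bad arcs. We fix a realization for which this holds for a sequence of values $\eta\to0$, and for which the conclusions of Section~\ref{sec:upper} hold. In particular, every $\sigma_t$ has finitely many atoms.

The rest of the proof is deterministic. Fix any $t\in[0,2\pi]$. At level $n$, let $s=s_n$ be a grid point with $|s-t|\leq\eps^5$, and let ``bad'' refer to $(Y_s,\sigma_s)$.

\subsection{Identification of the chaos}
Every sequence of levels has a subsequence along which the bad arcs shrink to a finite set $S$. Add the atoms of $\sigma_t$ to $S$. Let $f$ be continuous with compact support in $\T\setminus S$, and let $\omega_f$ be its modulus of continuity. Far enough along the subsequence, $f$ vanishes on the bad arcs. The other arcs have total $\M_\eps[Y_s]$-mass at most $M+1$, and
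\[
|\M_\eps[Y_s](f)-\sigma_s(f)|\leq\eps^{1/m}\sup|f|+(2M+1)\,\omega_f(2\pi\rho)\longrightarrow0 .
\]
By \eqref{eq:lip}, $\sigma_{s_n}\to\sigma_t$ weakly and $\M_\eps[Y_t]=(1+O(\eps^4))\M_\eps[Y_s]$. Hence $\M_\eps[Y_t](f)\to\sigma_t(f)=\sigma_t^c(f)$. This shows that $\sigma_t^c$ is the chaos of $Y_t$.

If $\sigma^c_t$ vanished on an arc, then $\sigma_t$ would vanish on a smaller arc. The function $\varphi_0$ would continue analytically across that arc with unimodular values, and $\mu$ would be discrete there. This contradicts Fact~\ref{fact:carrier}, so $\sigma_t^c$ has full support.

\subsection{The local dimension}
Call $x$ \emph{$n$-typical} if
\[
\eps^{1-a+2\eta}\leq\sigma_t(B(x,\eps))\leq\eps^{1-a-2\eta},\qquad\eps=2^{-n},
\]
and let $A_n$ be the set of all other points. It suffices to show that $\sigma_t^c$-almost every point is $n$-typical for all large $n$.

For a Borel set $S$, denote by $S^+$ its open $\eps/4$-neighbourhood. By mollification there is $f$ with $\mathbf 1_S\leq f\leq\mathbf 1_{S^+}$ and $\sum|n||\hat f(n)|\lesssim\eps^{-2}$. So \eqref{eq:lip} gives
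\begin{equation}\label{eq:prokhorov}
\sigma_t(S)\leq\sigma_s(S^+)+O(M\eps^3),\qquad\sigma_s(S)\leq\sigma_t(S^+)+O(M\eps^3).
\end{equation}
If $|x-x'|<\eps/4$, then $B(x,\eps)^+\subset B(x',2\eps)$ and $B(x',\eps/2)^+\subset B(x,\eps)$. Hence $A_n^+\subset T_\eps(\sigma_s)$ for large $n$. Let $B_n$ be the union of the tripled bad arcs. The set $(A_n\setminus B_n)^+$ meets no bad arc, so another application of \eqref{eq:prokhorov} gives
\begin{equation}\label{eq:AB}
\sigma_t(A_n\setminus B_n)\leq2^{-n/m}+O(M2^{-3n}).
\end{equation}

It remains to rule out that continuous mass keeps returning to the bad arcs. Put $c=(1-a-2\eta)/(4m^2)$ and
\[
B_n'=\{x\in B_n:\ \sigma_t(B(x,20\rho_n))\leq2^{-cn}\}.
\]
Since $B_n$ consists of at most $9m$ arcs of length less than $20\rho_n$, we have $\sigma_t(B_n')\leq9m2^{-cn}$. By this bound, \eqref{eq:AB} and Borel--Cantelli, $\sigma_t$-almost every $x$ lies outside $(A_n\setminus B_n)\cup B_n'$ for all large $n$. Moreover, at most $9m$ points lie in $B_n$ for all large $n$, and these are not charged by $\sigma_t^c$. So for $\sigma_t^c$-almost every $x$ there are arbitrarily large $l$ with $x\notin B_l$, and then $x$ is $l$-typical.

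Take such an $x$, a large $l$ for which it is $l$-typical, and $n\in[2ml,(2m)^2l]$. Then $20\rho_n\leq2^{-l}$, so
\[
\sigma_t(B(x,20\rho_n))\leq2^{-l(1-a-2\eta)}\leq2^{-cn}.
\]
As $x\notin B_n'$, it follows that $x\notin B_n$, and thus $x$ is $n$-typical. We may repeat the argument with $2ml$ in place of $l$. By induction, $x$ is $n$-typical for every $n\geq2ml$. Letting $\eta\to0$ completes the proof of Theorem~\ref{thm1}.\qed

\section{On the existence of atoms: preparations}
We now allow $\gamma\in(0,\sqrt2]$. By Fact~\ref{fact:atoms}, we must find $k$ thin points at which $H_\mu$ takes the same value. Multiplying $\mu$ by a smooth positive function preserves the thin points, but it moves the values of $H_\mu$. We use $2k$ such perturbations to control the values and the difference quotients of $H_\mu$ at $k$ places. Splitting off finitely many Gaussian directions is also the main device of \cite{HS23}.

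\subsection{Thin points}
The next lemma is a variant of the multifractal analysis of the chaos, see \cite{RV14,Ber23}.

\begin{lemm}\label{lem:thin}
Let $0<d<1-\kappa$ and let $I$ be an arc. Almost surely there are a compact set $A\subset I$ on which $G_{\mu^1}$ is bounded, and a probability measure $\lambda$ on $A$ with $\sup_{x,\delta}\delta^{-d}\lambda(B(x,\delta))<\infty$.
\end{lemm}
\begin{proof}
Since $\kappa=\frac12((1-a)/\gamma)^2$, we can choose $q>(1-a)/\gamma$ with $1-q^2/2>d$. Let $\lambda'$ be the chaos of $V^1$ with parameter $-q$. We have $e^{-\gamma qK_1(x)}\lesssim|x|^{\gamma q}$ and $2-\gamma q<1+a$. By Fact~\ref{fact:shifts} and \eqref{eq:seiberg}, almost surely $G_{\mu^1}$ is finite $\lambda'$-almost everywhere.

By Fact~\ref{fact:carrier}, applied to $\lambda'$, the set $\{G_{\mu^1}<\infty\}$ has dimension greater than $d$ in every closed arc. It is the union of the compact sets $\{G_{\mu^1}\leq L\}$. Frostman's lemma \cite[Theorem~8.8]{Mat95} finishes the proof.
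\end{proof}

The measures $\mu$ and $\mu^1$ are comparable. Hence this lemma and Fact~\ref{fact:atoms} already complete the proof of part (3) of Theorem~\ref{thm2}.

\subsection{A deterministic intersection estimate}
Fix $k$ and points $q_1<\dots<q_{2k}$ in $(1/3,2/3)$. The function $\sum_i(u-q_i)^{-1}$ has a zero between any two consecutive $q_i$. Let $p_1,\dots,p_k$ be $k$ of these zeroes. The linear map
\[
\Lambda z=\Big(\sum_i\frac{z_i}{p_j-q_i},\ -\sum_i\frac{z_i}{(p_j-q_i)^2}\Big)_{1\le j\leq k}
\]
of $\R^{2k}$ is invertible. Indeed, the numerator of $\sum_iz_i/(u-q_i)$ has degree less than $2k$, so it cannot have $k$ double zeroes unless $z=0$.

Let $\ell>0$ be a small number, to be chosen depending only on $k$. Put $I_j=[p_j-\ell,p_j+\ell]$ and $J_i=(q_i-\ell,q_i+\ell)$, and let $J_i'$ be the middle half of $J_i$. Fix smooth functions $0\leq f_i\leq1$ which are positive exactly on $J_i$ and equal to $1$ on $J_i'$. For $\tau\in\R^{2k}$ write $f_\tau=\sum_i\tau_if_i$. We work on the large circle $\T_r=\R/(2\pi/r)\Z$, with the kernel $\mathsf k_r(u)=\frac r2\cot\frac{ru}2$.

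\begin{defi}\label{def:regular}
Fix $d\in(0,1)$. A finite measure $\omega$ on $\T_r$ is \emph{$L$-regular} if the following conditions hold.
\begin{enumerate}
\item For every $i$, $\omega(J_i)\leq L$ and $\omega(J_i')\geq1/L$.
\item For every $j$ there are a compact set $A_j\subset I_j$ and a probability measure $\lambda_j$ on $A_j$ such that $\lambda_j(B(u,\delta))\leq L\delta^d$ for all balls, and
\[
\int\big(|u-w|^{-1}+|u-w|^{-2}\big)\,d\omega(w)\leq L\qquad\text{for }u\in A_j .
\]
\end{enumerate}
\end{defi}

A compact set has positive $\zeta$-capacity if it carries a non-zero measure $\pi$ with $I_\zeta(\pi)\coloneqq\iint|v-v'|^{-\zeta}d\pi(v)\,d\pi(v')<\infty$. Its Hausdorff dimension is then at least $\zeta$. The proof below follows the energy method for projections and intersections \cite{Kau68,Mat95}.

\begin{prop}\label{prop:intersection}
Let $0<\zeta<1-k(1-d)$ and $L\geq1$. There are $R,c>0$ with the following property. Let $r\leq\ell$, let $\omega$ be $L$-regular on $\T_r$, and put
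\[
F_\tau(u)=\int\mathsf k_r(u-w)\,e^{\gamma f_\tau(w)}\,d\omega(w).
\]
Then $[1,\infty)\cap\bigcap_jF_\tau(A_j)$ has positive $\zeta$-capacity for a set of $\tau\in[0,R]^{2k}$ of Lebesgue measure at least $c$.
\end{prop}
\begin{proof}
\emph{Change of parameters.} Let $N\geq L/\ell$ be large, and put $z_i=N^{-1}\int_{J_i}e^{\gamma\tau_if_i}d\omega$. This is a strictly increasing function of $\tau_i$. By condition (1), the cube $\mathcal Z=[1/2,3/2]^{2k}$ corresponds to a subset of $[0,R]^{2k}$, where $R=\gamma^{-1}\log(2NL)$. On that subset $dz_i/d\tau_i\leq\gamma z_i\leq3$. It is therefore enough to obtain the conclusion with probability bounded below, when $z$ is uniform in $\mathcal Z$. Write $\Phi_z=F_\tau/N$.

\emph{Transversality.} For $x,y\in\prod_jA_j$ with $x_j\neq y_j$ for all $j$, let
\[
\Psi(z)=\Big(\Phi_z(x_j),\ \frac{\Phi_z(x_j)-\Phi_z(y_j)}{x_j-y_j}\Big)_{1\le j\leq k}.
\]
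We have $|\mathsf k_r(u)|\leq1/|u|$ and
\[
|\mathsf k_r(u-w)-\mathsf k_r(u'-w)|\lesssim\frac{|u-u'|}{|u-w|\,|u'-w|}.
\]
By condition (2) and Cauchy--Schwarz, the part of $\omega$ outside $\bigcup_iJ_i$ contributes to $\Psi$ a constant vector of size $O(L/N)$. The contribution of $J_i$ is $z_i$ times an average over $w\in J_i$ of the vectors
\[
\Big(\mathsf k_r(x_j-w),\ \frac{\mathsf k_r(x_j-w)-\mathsf k_r(y_j-w)}{x_j-y_j}\Big)_{1\le j\leq k}.
\]
Its derivative in $z_i$ is another average of the same vectors, with weight $f_ie^{\gamma\tau_if_i}d\omega$. All these vectors are within $O(\ell)$ of the $i$-th column of $\Lambda$. Consequently $\|\Psi-\Lambda\|_{C^1(\mathcal Z)}\leq C_k\ell$.

We now fix $\ell$ so small that the following holds, with constants depending only on $k$. The map $\Psi$ is injective and its Jacobian has modulus $\asymp1$. Its image contains the cube of some fixed half-side $2b>0$ centered at $\Lambda(1,\dots,1)$. Finally, $|\Phi_z(x_j)-\Phi_z(y_j)|\asymp|x_j-y_j|$ for all $z\in\mathcal Z$. The last property holds because the corresponding coordinates of $\Lambda z$ are bounded away from $0$ on $\mathcal Z$. We also require $N\geq2/b$.

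\emph{Moment estimates.} By the choice of the $p_j$, the first entry of each pair in $\Lambda(1,\dots,1)$ is zero. So for $v\in[b/2,b]$ and $\delta<b$,
\begin{equation}\label{eq:first}
\PP\big(|\Phi_z(x_j)-v|\leq\delta\text{ for all }j\big)\gtrsim\delta^k .
\end{equation}
Next consider the event that $|\Phi_z(x_j)-v|\leq\delta$ and $|\Phi_z(y_j)-v'|\leq\delta$ for all $j$. It is empty unless $|x_j-y_j|+\delta\asymp|v-v'|+\delta$ for all $j$. In that case it confines $\Psi(z)$ to a box of volume
\begin{equation}\label{eq:second}
\lesssim\prod_j\delta\min\Big(1,\frac\delta{|x_j-y_j|}\Big)\asymp\Big(\frac{\delta^2}{|v-v'|+\delta}\Big)^k,
\end{equation}
and its probability obeys the same bound.

Let $\pi_\delta$ be the random measure on $[b/2,b]$ with density
\[
v\mapsto\prod_j\delta^{-1}\lambda_j\{u:|\Phi_z(u)-v|\leq\delta\}.
\]
The $\lambda_j$ have no atoms, so pairs with $x_j=y_j$ may be ignored. Integrating \eqref{eq:first} and \eqref{eq:second} gives
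\[
\E[\pi_\delta(\R)]\gtrsim1,\qquad\E[I_\zeta(\pi_\delta)]\lesssim L^k\iint_{[b/2,b]^2}|v-v'|^{-\zeta-k(1-d)}\,dv\,dv'<\infty .
\]
Also $\pi_\delta(\R)^2\lesssim I_\zeta(\pi_\delta)$. By the Paley--Zygmund and Markov inequalities there is $c'>0$, depending only on $k,d,\zeta,L$, such that
\[
\PP\big(\pi_\delta(\R)\geq c',\ I_\zeta(\pi_\delta)\leq1/c'\big)\geq c'.
\]
With probability at least $c'$, this event occurs for infinitely many dyadic $\delta$. A weak limit along those $\delta$ is non-zero and has finite energy. It is carried by $[b/2,b]\cap\bigcap_j\Phi_z(A_j)$, because the sets $\Phi_z(A_j)$ are compact. Multiplication by $N$ gives the claim.
\end{proof}

\subsection{Perturbations at small scales}
The property of having a multiple point is not a tail event. The following observation will replace a zero-one law.

\begin{lemm}\label{lem:mixing}
Let $F$ be a bounded measurable function of $X$. For every $R$,
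\[
\lim_{r\to0}\ \sup_{\tau\in[0,R]^{2k}}\E\big|F(X+f_\tau(\cdot/r))-F(X)\big|=0 .
\]
\end{lemm}
\begin{proof}
Every Fourier coefficient of $f_\tau(\cdot/r)$ is $O(r)$, so the claim holds for bounded Lipschitz functions $F'$ of finitely many coefficients. Such functions are dense in $L^2$. The norms $\|f_\tau(\cdot/r)\|_*$ are uniformly bounded, so Fact~\ref{fact:shifts} and Cauchy--Schwarz give $\E|(F-F')(X+f_\tau(\cdot/r))|\lesssim\|F-F'\|_{L^2}$. The general case follows.
\end{proof}

\section{Proof of the lower bound on the exceptional sets}
Assume $k\kappa<1$. Fix $0<\zeta<1-k\kappa$, and choose $0<d<1-\kappa$ with $\zeta<1-k(1-d)$. We zoom in on $\mu$ at a point sampled from the chaos with parameter $1$. By Fact~\ref{fact:shifts}, this means studying $\mu'=e^{\gamma C}\mu$ near the origin. The inequalities
\[
a<\gamma<1+a
\]
ensure that $\mu'$ is finite and that its Hilbert transform near $0$ is dominated by nearby mass.

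For dyadic $r\le\ell$, put $\mathfrak m_r=r^{1+a-\gamma}e^{\gamma U^r(0)}$, and let $\omega_r$ be the image of $\mu'/\mathfrak m_r$ on $\T_r$ under $x\mapsto x/r$. By \eqref{eq:U},
\begin{equation}\label{eq:large}
\mathfrak m_r/r\to\infty\quad\text{in probability as }r\to0 .
\end{equation}

\begin{lemm}\label{lem:tight}
As $L\to\infty$, the probability that $\omega_r$ is $L$-regular tends to $1$, uniformly in $r$.
\end{lemm}
\begin{proof}
By \eqref{eq:U}, \eqref{eq:factor} and Fact~\ref{fact:moments}, on $[-1,1]$ we have
\[
D_r^{-1}|w|^{-\gamma}\tilde\mu_r\leq\omega_r\leq D_r|w|^{-\gamma}\tilde\mu_r .
\]
Here the variables $D_r$ are tight, and $\tilde\mu_r$ has the fixed law of $\mu^1|_{[-1,1]}$. The measure $|w|^{-\gamma}\tilde\mu_r$ is finite by \eqref{eq:seiberg}. We may assume that all $I_j$ and $J_i$ lie in $[1/4,3/4]$. Fact~\ref{fact:carrier} and Lemma~\ref{lem:thin} then give both conditions of Definition~\ref{def:regular}, with tight constants, for the restriction of $\omega_r$ to $[-1,1]$.

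It remains to show that $\int_{|w|>1}|w|^{-1}d\omega_r$ is tight. The region $|w|>1/r$ contributes at most $r\mu'(\T)/\mathfrak m_r$, which is tight by \eqref{eq:large}. Let $S_j$ be the contribution of $2^{j-1}<|w|\leq2^j$, where $\rho=2^jr\leq1$. By \eqref{eq:factor},
\[
S_j\lesssim2^{j(a-\gamma)}e^{\gamma(U^\rho(0)-U^r(0))}W_\rho,\qquad W_\rho\coloneqq\frac{\mu^\rho([-\rho,\rho])}\rho\sup_{|x|\leq\rho}e^{\gamma(U^\rho(x)-U^\rho(0))}.
\]
The Gaussian $U^\rho(0)-U^r(0)$ has variance $j\log2$, and $\E[W_\rho^{1/2}]\lesssim1$. For $p\leq1/4$, Cauchy--Schwarz gives
\[
\E[S_j^p]\lesssim2^{j(p(a-\gamma)+p^2\gamma^2)}.
\]
The exponent is negative for small $p$. By subadditivity, $\E[(\sum_jS_j)^p]$ is bounded.
\end{proof}

Fix $\delta>0$. Let $\mathcal G$ be the set of finite measures $\nu$ on $\T$ for which
\[
\big\{v\geq1/\delta:\ H_\nu=v\text{ at $k$ distinct thin points of $\nu$ in }(-\delta,\delta)\big\}
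\]
contains a compact set of positive $\zeta$-capacity. The set $\mathcal G$ is a countable union of closed sets, since $G_\nu(x)$ is lower semicontinuous in $(\nu,x)$ and $H_\nu(x)$ is continuous on each set $\{G_\nu(x)\leq L\}$.

We claim that $\mu'\in\mathcal G$ almost surely. Suppose instead that $p_0\coloneqq\PP(\mu'\notin\mathcal G)>0$. By \eqref{eq:large} and Lemma~\ref{lem:tight}, there is $L$ such that for all small $r$ the event
\[
\mu'\notin\mathcal G,\qquad\omega_r\text{ is $L$-regular},\qquad2\mathfrak m_r/r\geq1/\delta
\]
has probability at least $p_0/2$. On this event, apply Proposition~\ref{prop:intersection} to $\omega_r$. For $u\in\bigcup_jA_j$, the point $ru$ is thin for $\nu=e^{\gamma f_\tau(\cdot/r)}\mu'$, and
\[
H_\nu(ru)=\frac{2\mathfrak m_r}r\,F_\tau(u).
\]
Thus $\nu\in\mathcal G$ for a set of $\tau$ of measure at least $c$. By Fubini's theorem,
\[
\int_{[0,R]^{2k}}\PP\big(\mu'\notin\mathcal G,\ e^{\gamma f_\tau(\cdot/r)}\mu'\in\mathcal G\big)\,d\tau\geq\frac{c\,p_0}2
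\]
for all small $r$, with $R$ and $c$ independent of $r$. This contradicts Lemma~\ref{lem:mixing}, and the claim follows.

Let $\lambda$ be the chaos of $X$ with parameter $1$. By the claim, Fact~\ref{fact:shifts} and stationarity, almost surely the rotated measure $\mu(x+\cdot)$ belongs to $\mathcal G$ for $\lambda$-almost every $x$ and all rational $\delta$. Such points $x$ are dense. The map $v\mapsto(iv-1)/(iv+1)$ is locally bi-Lipschitz and tends to $1$ at infinity. Fact~\ref{fact:atoms} therefore shows that, almost surely,
\[
\dimH(E_k(I)\cap J)\geq\zeta
\]
for all open arcs $I$ and all open arcs $J$ containing $\alpha=1$.

In terms of the family $(\sigma_t)$, this is a statement about all neighbourhoods of $t=0$. For rational $s$, the measure $\sigma_s$ has the law of $\mu$ by Theorem~\ref{thm3}, and the family that it generates is $(\sigma_{s+t})_t$. So the same statement holds around every rational $s$, and hence for all open arcs $J$. Letting $\zeta\uparrow1-k\kappa$ completes the proof of Theorem~\ref{thm2}.\qed

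\section{Blaschke product property for all Frostman shifts}
We finally prove Theorem~\ref{thm4}. The function $\varphi$ is inner, since $\mu$ is singular. Suppose that $(\varphi-\alpha)/(1-\overline\alpha\varphi)$ has a non-trivial singular factor for some $\alpha\in\D$. That factor tends to $0$ non-tangentially at some point $x$ \cite[Theorem~II.6.2]{Gar07}. There $P[\mu]$ has the non-tangential limit $(1-|\alpha|^2)/|1-\alpha|^2\in(0,\infty)$. By Loomis' converse to Fatou's theorem for positive measures \cite{Loo43}, the distribution function of $\mu$ has a finite positive derivative at $x$. We show that almost surely no such point exists, following the pattern of the classical proof that Brownian motion is nowhere differentiable.

Fix a small $\delta>0$. For $y\in\T$, $b\in\mathbb Q$ and integers $n>j_0\geq0$, let $\mathcal E$ be the set of measures $\nu$ satisfying
\[
\big|\log\big(4^j\nu(y+[4^{-j},2\cdot4^{-j}])\big)-b\big|\leq\delta\qquad\text{for }j_0<j\leq n .
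\]
If the derivative at $x$ is finite and positive, there are $b$ and $j_0$ such that $\mu\in\mathcal E$ for every $n>j_0$ and every $y$ with $|y-x|\leq4^{-n}$. By a union bound over $O(4^n)$ points $y$, it suffices to prove that $\PP(\mu\in\mathcal E)\leq5^{-m}$, where $m=n-j_0$.

Let $\chi$ be smooth, equal to $1$ on $[1,2]$ and supported in $(3/4,3)$. Put $\chi_j(x)=\chi(4^j(x-y))$. From $|\hat\chi_j(l)|\lesssim4^{-j}(1+4^{-j}|l|)^{-3}$ we get $|\langle\chi_i,\chi_j\rangle_*|\lesssim4^{-|i-j|}$. Hence $\chi_\tau=\sum_{j_0<j\leq n}\tau_j\chi_j$ satisfies $\|\chi_\tau\|_*^2\leq C_0m$ for $\tau\in[0,1]^m$, where $C_0$ depends only on $\chi$.

The weight $e^{\gamma\chi_\tau}$ multiplies the mass of the $j$-th arc by exactly $e^{\gamma\tau_j}$. The events $\{e^{\gamma\chi_\tau}\mu\in\mathcal E\}$ are therefore disjoint when $\tau$ runs over a grid of mesh $3\delta/\gamma$ in $[0,1]^m$. One of them has probability at most $(3\delta/\gamma)^m$. For that $\tau$, Fact~\ref{fact:shifts} and Cauchy--Schwarz give
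\[
\PP(\mu\in\mathcal E)\leq e^{C_0m/2}\,\PP(e^{\gamma\chi_\tau}\mu\in\mathcal E)^{1/2}\leq\big(3\delta e^{C_0}/\gamma\big)^{m/2}.
\]
This is at most $5^{-m}$ if $\delta$ is small enough.\qed

\appendix
\section{Proof of Lemma \ref{lem:rate}}\label{sec:appendix}
We may assume that $\eps$ is small and $\sup|f|\leq1$. Put $\rho'=\eps^{1/2}$ and $W=V^\rho-V^{\rho'}$. Let $w=e^{\gamma W-a\E[W^2]}$, and define $w_\eps$ in the same way from $\psi_\eps*W$. Then
\[
\mu^\rho=w\mu^{\rho'},\qquad\mu^\rho_\eps=w_\eps\mu^{\rho'}_\eps .
\]
The variables $w(x)$ and $w_\eps(x)$ are the densities of two Cameron--Martin shifts of the law of $W$. Their $L^1$-distance is at most the distance between the shifts, so
\[
\E|w_\eps(x)-w(x)|\leq\gamma\|\psi_\eps*W(x)-W(x)\|_{L^2}\lesssim(\eps/\rho')^{1/2}=\eps^{1/4}.
\]
We may thus replace $w_\eps$ by $w$ at the cost of an error $O(\eps^{1/4})$.

Divide $\T$ into arcs $J$ with lengths between $\rho'$ and $2\rho'$, and set
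\[
\Delta_J=\int_Jfw\,d\big(\mu^{\rho'}_\eps-\mu^{\rho'}\big).
\]
Given $W$, these variables are centered, and they split into a bounded number of families of independent variables. Fix $1<p<\min(2,1/a)$. By Jensen's inequality and Fact~\ref{fact:moments},
\[
\E|\Delta_J|^p\lesssim\E[w(0)^p]\,(\rho')^p\leq(\rho')^{p-ap(p-1)}.
\]
The von Bahr--Esseen inequality \cite{vBE65}, applied to each family, yields
\[
\E\Big|\sum_J\Delta_J\Big|^p\lesssim\sum_J\E|\Delta_J|^p\lesssim(\rho')^{(p-1)(1-ap)}.
\]
The exponent is positive, which proves the lemma.\qed

\end{document}
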